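\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Orders of units in integral group rings without blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caicedo and Margolis showed that if a finite group $G$ has a Sylow $p$-subgroup of order $p$, then for any prime $q$ a normalized unit of order $pq$ exists in $\ZZ G$ exactly when $G$ has an element of that order. We give a short proof which uses neither blocks nor Young tableaux. It does not use the hypothesis on the Sylow subgroup either, and so it answers the Prime Graph Question for all finite groups. The method is to split the $p$-adic group ring into two direct summands by comparing two cohomology classes.
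\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $\V(\ZZ G)$ be the group of \emph{normalized units} of its integral group ring, i.e.\ of the units with coefficient sum $1$. A recurring theme in the study of $\ZZ G$ is how much the torsion elements of $\V(\ZZ G)$ have in common with the elements of $G$, cf.\ \cite{Seh93, JdR16}. Zassenhaus expected each of them to be conjugate in $\QQ G$ to an element of $G$. This was disproved in \cite{EM18}. The Spectrum Problem asks only that each of them has the order of an element of $G$, which is true when $G$ is solvable \cite{Her08}. Kimmerle \cite{Kim06} singled out the case of two primes.

\begin{quote}
\textbf{Prime Graph Question:} Let $p$ and $q$ be different primes. If $\V(\ZZ G)$ has an element of order $pq$, must $G$ have one?
\end{quote}

The main theorem of Caicedo and Margolis \cite[Theorem 1.1]{CM21} says that the answer is positive, also for $q=p$, provided a Sylow $p$-subgroup of $G$ has order $p$. Our purpose is to give a simple proof of their theorem. The proof makes no use of the Sylow subgroup, so we state the result without this hypothesis.

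\begin{theorem}\label{main}
Let $G$ be a finite group and let $p$ and $q$ be primes, possibly equal. Then $\V(\ZZ G)$ has an element of order $pq$ if and only if $G$ has one.
\end{theorem}

The case $p=q$ goes back to Cohn and Livingstone \cite{CL65}. The Prime Graph Question was answered for solvable groups in \cite{Kim06} and reduced to almost simple groups in \cite{KK17}. The results closest to ours come from the lattice method of \cite{BM17}. It was combined with the theory of cyclic blocks in \cite{BM19}, under an assumption on the Brauer tree. This assumption was removed in \cite{CM21} by carrying inequalities for Littlewood--Richardson tableaux along the tree, with the primes $2$ and $3$ covered by separate earlier results. Eisele and Margolis refined the method for blocks of defect $1$ \cite{EM22} and adapted it to certain $2$-blocks of defect $2$ and $3$ \cite{EM24}. All of these applications to blocks depend on a detailed description of the block in question. To our knowledge the general case has remained open, cf.\ \cite{Ver26}.

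With a little more work our argument also gives the following, which was proved in \cite[Theorem 1.2]{EM22} for units of order $p$ when a Sylow $p$-subgroup has order $p$.

\begin{theorem}\label{primeorder}
Let $G$ be a finite group. Every element of prime order in $\V(\ZZ G)$ is conjugate in $\QQ G$ to an element of $G$.
\end{theorem}

We deduce Theorem~\ref{main} from an identity, Theorem~\ref{identity}. For a unit $u$ of order $pq$ with $p\neq q$, it says that the coefficients of $u$ at the elements of order divisible by $p$ add up to $1$. The same holds for $q$. Since the sum of all the coefficients is $1$ and not $2$, the two sets of elements will have to meet.

To prove the identity we let $G\times\langle u\rangle$ act on $\ZZ_pG$ from both sides. This is the well-known double action formalism, see \cite[Section 38.6]{Seh93} or \cite[Section 2]{EM18}. We show that no indecomposable summand contributes both to the conjugacy classes of order divisible by $p$ and to the other classes. The idea for this step comes from Carlson's theorem that the variety of an indecomposable module is connected \cite{Car84}. We prove what we need directly and do not use varieties.

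Section~\ref{sec:prelim} lists the results we quote, all of which are classical. Section~\ref{sec:prep} contains three short lemmas, and Theorem~\ref{main} is proved in Section~\ref{sec:proofs}. Section~\ref{sec:appl}, on which nothing else depends, proves Theorem~\ref{primeorder}.

\section{Preliminaries and Notation}\label{sec:prelim}

We fix a finite group $G$ and a prime $p$, and write $R=\ZZ_p$ for the ring of $p$-adic integers. The order of a group element $x$ is $o(x)$, and $x$ is \emph{$p$-singular} if $p\mid o(x)$.

\subsection{Units in integral group rings}
For $u=\sum_{g\in G}u_gg\in\ZZ G$ the \emph{partial augmentation} $\varepsilon_g(u)$ is the sum of the coefficients of $u$ over the conjugacy class of $g$. For a positive integer $n$ we set
$$\sigma_n(u)=\sum_{g\in G,\ n\mid o(g)}u_g .$$

\begin{lemma}\label{vanishing}
Let $1\neq u\in\V(\ZZ G)$ have finite order. Then $\varepsilon_g(u)=0$ in each of the following cases:
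\begin{enumerate}
\item $g=1$ (Berman--Higman) \cite[Proposition 1.5.1]{JdR16};
\item some prime divides $o(g)$ but not $o(u)$ \cite{MRSW87}, see also \cite[Theorem 2.3]{Her06}.
\end{enumerate}
\end{lemma}

\subsection{Lattices}
Let $X$ be a finite group. For an $RX$-module $A$ we write $A^X$ for the fixed points, and $\Tr_X(a)=\sum_{x\in X}x\cdot a$ for $a\in A$. An \emph{$RX$-lattice} is an $RX$-module $L$ which is free of finite rank over $R$. Its character is denoted by $\chi_L$. The group $X$ acts by conjugation on $\End_R(L)\cong L^*\otimes_RL$, with fixed points $\End_{RX}(L)$. If $L$ is a projective $RX$-module, then so is $\End_R(L)$. If $L$ is indecomposable, then $\End_{RX}(L)$ is a local ring whose radical contains $p$ \cite[Section 6]{CR81}.

\subsection{Cohomology}
Groups act trivially on $R$, the letter $d$ stands for a positive even integer, and $\alpha|_X$ is the restriction of a class $\alpha$ to a subgroup $X$. We use four standard facts.

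\begin{itemize}
\item[(C1)] For a finite cyclic group $X$ there is an isomorphism $H^d(X,A)\cong A^X/\Tr_X(A)$ which is natural in the $RX$-module $A$ \cite[Chapter VIII, \S4]{Ser79}. We fix one for each $X$ and say that an element of $A^X$ \emph{represents} the corresponding class. In particular $H^d(X,R)\cong R/|X|R$.

\item[(C2)] Let $G$ be normal in a finite group $\Gamma$ and let $A$ be an $R\Gamma$-module which is projective over $RG$. Then $H^i(G,A)=0$ for all $i>0$, and so the inflation $H^d(\Gamma/G,A^G)\to H^d(\Gamma,A)$ is bijective \cite[Chapter VII, \S6, Proposition 5]{Ser79}.

\item[(C3)] A complex representation $\rho$ of a finite group $X$ has Chern classes $c_i(\rho)\in H^{2i}(X,\ZZ)$, which we map to $H^{2i}(X,R)$. They commute with pullback along group homomorphisms. The total class $c(\rho)=1+c_1(\rho)+c_2(\rho)+\cdots$ satisfies $c(\rho\oplus\rho')=c(\rho)c(\rho')$. If $\lambda$ is a linear character and $j\in\ZZ$, then $c(\lambda^j)=1+jc_1(\lambda)$. See \cite[Appendix]{Ati61}.

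\item[(C4)] If $X$ is cyclic of order $n$, then $H^*(X,R)=R[t]/(nt)$, where $t$ is the first Chern class of any faithful linear character, cf.\ \cite{Ati61}.
\end{itemize}

Let $X$ be a finite cyclic group with a subgroup $Q$ of order $p$. A faithful character of $X$ is faithful on $Q$, so by (C4) restriction maps $H^d(X,R)\cong R/|X|R$ onto $H^d(Q,R)\cong R/pR$. Hence, if $a\in R$ represents $\alpha\in H^d(X,R)$, then
\begin{equation}\label{unit}
a \text{ is a unit of } R\iff \alpha|_Q\neq0 .
\end{equation}

\section{Preparatory results}\label{sec:prep}

The first two lemmas are known, and we include their proofs. The first is a form of a theorem of Swan \cite{Swa60}, with the usual proof by Chern classes.

\begin{lemma}\label{swan}
For some even $d>0$ there is $\gamma\in H^d(G,R)$ such that $\gamma|_Q\neq0$ for every subgroup $Q$ of order $p$ in $G$.
\end{lemma}

\begin{proof}
There is nothing to prove unless $|G|=pk$ for an integer $k$. Let $\rho$ be the regular representation of $G$. Its restriction to $Q$ contains every linear character $k$ times, so $c(\rho)|_Q=\prod_{j=1}^{p-1}(1+jt)^k$ in $R[t]/(pt)$. Thus $\gamma=c_{k(p-1)}(\rho)$ restricts to $((p-1)!)^k\,t^{k(p-1)}\neq0$.
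\end{proof}

The second is the vanishing of projective characters on $p$-singular elements, with projectivity expressed through D.~G.~Higman's criterion.

\begin{lemma}\label{trace}
Let $X=\langle x\rangle$ have finite order $n$ divisible by $p$ and let $L$ be an $RX$-lattice. If $\Tr_X(h)$ is invertible for some $h\in\End_R(L)$, then $\chi_L(x)=0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity and consider the endomorphism $\theta=\sum_{i=0}^{n-1}\zeta^{-i}x^ihx^{-i}$ of $R[\zeta]\otimes_RL$. It is congruent to $\Tr_X(h)$ modulo the maximal ideal $(1-\zeta)$ of the local ring $R[\zeta]$, so it is invertible. Shifting the index of summation gives $x\theta x^{-1}=\zeta\theta$, i.e.\ $\theta^{-1}x\theta=\zeta x$. Taking traces we get $\chi_L(x)=\zeta\chi_L(x)$.
\end{proof}

The next lemma supplies endomorphisms of the form $\Tr_X(h)$. From now on $U$ is a finite cyclic group and $\Gamma=G\times U$. We view $G$ and $U$ both as subgroups and as quotients of $\Gamma$. Given $d$, we denote by $\beta\in H^d(\Gamma,R)$ the inflation of the class in $H^d(U,R)$ represented by $1$.

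\begin{lemma}\label{ratio}
Let $L$ be an $R\Gamma$-lattice which is projective over $RG$ and let $\alpha\in H^d(\Gamma,R)$. Then there is $f\in\End_{R\Gamma}(L)$ with the following property. If $X$ is any cyclic subgroup of $\Gamma$, and $a,b\in R$ represent $\alpha|_X$ and $\beta|_X$ respectively, then
$$a-bf\in\Tr_X(\End_R(L)).$$
\end{lemma}

\begin{proof}
Set $E=\End_R(L)$. For $e\in E^\Gamma$ let $e_*$ be the map on cohomology induced by the homomorphism $r\mapsto re$ from $R$ to $E^G\subseteq E$. As $E$ is projective over $RG$, by (C2) the class $(\mathrm{id}_L)_*\alpha$ is inflated from a class in $H^d(U,E^G)$. Let $f\in(E^G)^U=E^\Gamma$ represent the latter class. By naturality in (C1), this class is the image under $f_*$ of the class in $H^d(U,R)$ represented by $1$. Inflating, we obtain
$$(\mathrm{id}_L)_*\alpha=f_*\beta\quad\text{in } H^d(\Gamma,E).$$
Now restrict to $X$. In $H^d(X,E)\cong E^X/\Tr_X(E)$ the left side is represented by $a\cdot\mathrm{id}_L$ and the right side by $bf$.
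\end{proof}

\section{Proofs of main results}\label{sec:proofs}

In this section $p$ divides $|U|$, and $C$ denotes the subgroup of order $p$ in $U$. We call a $p$-singular element $x\in\Gamma$ \emph{vertical} if $C\leq\langle x\rangle$, and \emph{oblique} otherwise. We first look at one indecomposable lattice and then at the whole group ring.

\begin{proposition}\label{dichotomy}
Let $L$ be an indecomposable $R\Gamma$-lattice which is projective over $RG$. Then $\chi_L$ vanishes on all vertical elements or on all oblique elements.
\end{proposition}

\begin{proof}
Let $\alpha\in H^d(\Gamma,R)$ be the inflation of the class $\gamma$ from Lemma~\ref{swan}, and take $f$ as in Lemma~\ref{ratio}. For a $p$-singular element $x$ let $a,b\in R$ represent the restrictions of $\alpha,\beta$ to $\langle x\rangle$, and let $Q$ be the subgroup of order $p$ in $\langle x\rangle$. By Lemmas~\ref{trace} and~\ref{ratio} we have $\chi_L(x)=0$ whenever $a-bf$ is a unit of the local ring $\End_{R\Gamma}(L)$. Note that $f$ does not depend on $x$.

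Assume first that $f$ is a unit, and let $x$ be vertical. Then $Q=C$ maps trivially to $G$, so $\alpha|_Q=0$. On the other hand $\beta|_Q\neq0$, by \eqref{unit} applied to $U$. Applying \eqref{unit} to $\langle x\rangle$, we see that $a\in pR$ and that $b$ is a unit. Hence $a-bf$ is a unit.

Assume now that $f$ lies in the radical, and let $x$ be oblique. Then $Q\cap U=1$, so $Q$ maps isomorphically onto a subgroup of $G$, and $\alpha|_Q\neq0$ by the choice of $\gamma$. So $a$ is a unit by \eqref{unit}, and again $a-bf$ is a unit.
\end{proof}

\begin{theorem}\label{identity}
Let $u\in\V(\ZZ G)$ have order $p^km$, where $k\geq1$ and $p\nmid m$. Then $\sigma_{p^k}(u)=1$.
\end{theorem}

\begin{proof}
Take $U=\langle u\rangle$ and let $\Gamma$ act on $M=RG$ by $(g,w)\cdot z=wzg^{-1}$. Computing the trace in the basis $G$ gives $\chi_M(g,w)=\sum_{h\in G}w_{hgh^{-1}}$. So for $w\in U$ and any union $S$ of conjugacy classes of $G$ we have
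\begin{equation}\label{coefficients}
\frac1{|G|}\sum_{g\in S}\chi_M(g,w)=\sum_{g\in S}w_g .
\end{equation}
The module $M^G$ is spanned by $\sum_{g\in G}g$, which is fixed by $U$ because $u$ is normalized. For a direct summand $L$ of $M$, averaging over $G$ projects $\QQ_p\otimes_RL$ onto $\QQ_p\otimes_RL^G$. Therefore
\begin{equation}\label{average}
\frac1{|G|}\sum_{g\in G}\chi_L(g,w)=\rank_R L^G\quad\text{for all } w\in U.
\end{equation}

As $M$ is free over $RG$, Proposition~\ref{dichotomy} applies to its indecomposable summands. Collecting them, we can write $M=A\oplus B$, where $\chi_A$ vanishes on vertical elements and $\chi_B$ vanishes on oblique elements. In particular $\chi_A$ and $\chi_M$ agree on oblique elements.

Let $w\in U$ be $p$-singular and let $p^\ell$ be the largest power of $p$ dividing $o(w)$. For $g\in G$ the element $(g,w)$ is $p$-singular and $\langle(g,w)\rangle\cap U=\langle w^{o(g)}\rangle$. So $(g,w)$ is oblique if $p^\ell\mid o(g)$, and vertical otherwise. From \eqref{coefficients} and \eqref{average} we get
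$$\sigma_{p^\ell}(w)=\frac1{|G|}\sum_{p^\ell\mid o(g)}\chi_M(g,w)=\frac1{|G|}\sum_{g\in G}\chi_A(g,w)=\rank_RA^G .$$
The right side is independent of $w$. Hence $\sigma_{p^k}(u)=\sigma_p(v)$ for a generator $v$ of $C$. By Lemma~\ref{vanishing} the partial augmentations of $v$ vanish at all elements of order prime to $p$. So $\sigma_p(v)$ is the sum of all coefficients of $v$, which is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
One direction is clear, since $G\leq\V(\ZZ G)$. For the other let $u\in\V(\ZZ G)$ have order $pq$. If $p=q$, then $\sigma_{pq}(u)=1$ by Theorem~\ref{identity}. If $p\neq q$, then Theorem~\ref{identity}, applied to each of the two primes, gives $\sigma_p(u)=\sigma_q(u)=1$. By Lemma~\ref{vanishing} the coefficients of $u$ at the elements of order prime to $pq$ add up to $0$. Thus
$$1=\sum_{g\in G}u_g=\sigma_p(u)+\sigma_q(u)-\sigma_{pq}(u)=2-\sigma_{pq}(u),$$
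and again $\sigma_{pq}(u)=1$. So $G$ has an element of order divisible by $pq$, and a power of it has order $pq$.
\end{proof}

\section{An application}\label{sec:appl}

So far we have used a single cohomology class of $G$. For units of prime order we use all Chern classes. They tell apart the conjugacy classes of elements of order $p$, an idea familiar from Quillen's work \cite{Qui71}. We write $g_p$ for the $p$-part of $g\in G$.

\begin{proof}[Proof of Theorem~\ref{primeorder}]
Let $u\in\V(\ZZ G)$ have order $p$. By \cite[Theorem 2.5]{MRSW87}, a normalized unit of order $n$ is conjugate in $\QQ G$ to an element of $G$ if and only if its $e$-th power has no negative partial augmentation for each divisor $e$ of $n$. In view of Lemma~\ref{vanishing} it is thus enough to show that $\varepsilon_y(u)\geq0$ for every $p$-element $y\in G$.

Define $U$, $\Gamma$ and $M$ as in the proof of Theorem~\ref{identity}. Let $L$ be an indecomposable summand of $M$ and set $T=\{g\in G:\chi_L(g,u)\neq0\}$. We claim that the $p$-parts of the elements of $T$ are all conjugate in $G$.

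Let $\alpha$ be the inflation of an arbitrary class $\gamma\in H^d(G,R)$, and take $f$ as in Lemma~\ref{ratio}. For $g\in T$ let $a,b\in R$ represent the restrictions of $\alpha,\beta$ to $\langle(g,u)\rangle$, and let $Q$ be the subgroup of order $p$ of this cyclic group. By Lemmas~\ref{trace} and~\ref{ratio}, the element $a-bf$ lies in the radical $J$ of $\End_{R\Gamma}(L)$.

Suppose $p^2\mid o(g)$. Then $Q\leq G$, so $b\in pR$ by \eqref{unit}. But if $\gamma$ is the class from Lemma~\ref{swan}, then $a$ is a unit, contradicting $a-bf\in J$. Hence there is a homomorphism $\varphi_g\colon U\to G$ with $u\mapsto g_p$, and $Q=\langle(g_p,u)\rangle$ is its graph.

Return to an arbitrary $\gamma$ and let $s_g\in R$ represent $\varphi_g^*\gamma\in H^d(U,R)\cong R/pR$. Then $(\alpha-s_g\beta)|_Q=0$ and $\beta|_Q\neq0$. By \eqref{unit} we have $a\equiv s_gb \pmod p$, and $b$ is a unit. So $s_g-f\in J$. For $g,h\in T$ it follows that $s_g-s_h\in J\cap R=pR$, i.e.\ $\varphi_g^*\gamma=\varphi_h^*\gamma$.

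We apply this to the Chern classes of a complex representation $\rho$ of $G$. Let $m_j(g)$ be the multiplicity of $e^{2\pi ij/p}$ as an eigenvalue of $\rho(g_p)$. By (C3) and (C4),
$$\prod_{j=1}^{p-1}(1+jt)^{m_j(g)}=\prod_{j=1}^{p-1}(1+jt)^{m_j(h)}\quad\text{in }\mathbb{F}_p[t].$$
Unique factorization gives $m_j(g)=m_j(h)$ for $1\leq j\leq p-1$, and then also for $j=0$ by counting dimensions. So all characters of $G$ agree on $g_p$ and $h_p$, which proves the claim.

Finally let $y$ be a $p$-element and let $S$ consist of the elements of $G$ whose $p$-part is conjugate to $y$. Write $M=L_1\oplus\cdots\oplus L_r$ with indecomposable $L_i$. By Lemma~\ref{vanishing} and \eqref{coefficients},
$$\varepsilon_y(u)=\sum_{g\in S}u_g=\sum_{i=1}^r\frac1{|G|}\sum_{g\in S}\chi_{L_i}(g,u).$$
By the claim, the function $g\mapsto\chi_{L_i}(g,u)$ vanishes on $S$ or vanishes outside $S$. So by \eqref{average} the $i$-th term is $0$ or $\rank_RL_i^G$, and $\varepsilon_y(u)\geq0$.
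\end{proof}

\end{document}
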